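\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{Measurable rigidity of circle homeomorphisms\\
with break points or critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ and $g$ be circle homeomorphisms with irrational rotation numbers.
Suppose that each of them either has break points with nontrivial total jump
or is a multicritical circle map. We prove that every measurable conjugacy
between $f$ and $g$ which respects Lebesgue null sets agrees almost everywhere
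with a homeomorphism. No arithmetic condition is imposed, and the rotation
numbers are not assumed equal. For $C^4$ maps with one critical point, and for
maps with one break and almost every rotation number, the conjugacy is a $C^1$
diffeomorphism composed with an iterate. We also prove that all these maps are
of Krieger type $\mathrm{III}_1$. They are therefore all orbit equivalent, and
none has an absolutely continuous $\sigma$-finite invariant measure.
\end{abstract}

\section{Introduction}

Let $f$ be an orientation preserving homeomorphism of $S^1=\R/\Z$ with
irrational rotation number $\rho_f$. We use the same letter for its lift. The
map $f$ has a unique invariant probability measure $\mu_f$. Under Denjoy's
hypotheses, $h_f(x)=\mu_f([0,x])$ conjugates $f$ to the rotation by $\rho_f$.
For smooth diffeomorphisms with Diophantine rotation number, $\mu_f$ has a
smooth density with respect to Lebesgue measure $l$, by the work of Arnold,
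Herman and Yoccoz (see \cite{He}). For maps with singularities the picture is
different. Two classes of such maps have been studied in depth.

\begin{defi}\rm
Let $\rho_f$ be irrational.
\begin{itemize}
\item[($\cB$)] We write $f\in\cB$ if $f$ is absolutely continuous, $\log Df$ is
the sum of an absolutely continuous function and a jump function of bounded
variation, and the \textbf{total jump} $\sigma_f=\prod_b\sigma_f(b)$ differs
from $1$. Here $b$ runs over the finite or countable set of break points, and
$\sigma_f(b)=Df_-(b)/Df_+(b)$.
\item[($\cC$)] We write $f\in\cC$ if $f$ is $C^3$ and has finitely many
critical points, at least one, and near each critical point $b$ we have
$f=f(b)+\phi|\phi|^{\gamma-1}$. Here $\phi$ is a $C^3$ local diffeomorphism
with $\phi(b)=0$, and $\gamma>1$ is the \textbf{order} of $b$.
\end{itemize}
\end{defi}

The next result is due to Dzhalilov and Khanin \cite{DK} for one break, to
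Dzhalilov, Liousse and Mayer \cite{DLM} for two, and to Dzhalilov, Mayer and
Safarov \cite{DMS1} in general.

\begin{theo}\label{old1}
If $f\in\cB$ has finitely many break points, then $\mu_f$ is singular with
respect to $l$.
\end{theo}

The condition $\sigma_f\ne1$ cannot be dropped, even if the breaks lie on
distinct orbits \cite{Te}. For critical maps, singularity was proved by Graczyk
and \'Swi\c{a}tek \cite{GS}. It was strengthened by de Faria and Guarino
\cite{dFG1}.

\begin{theo}\label{old2}
A map $f\in\cC$ has no $\sigma$-finite invariant measure which is absolutely
continuous with respect to $l$.
\end{theo}

Much of the later work compares two maps with the same rotation number. If they
have finitely many breaks and different total jumps, every topological
conjugacy between them is singular \cite{DMS2}. In the other direction,
renormalization gives the following rigidity theorems. Part (a) is due to
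Guarino, Martens and de Melo \cite{GMM}, and in the analytic case to Khanin and
Teplinsky \cite{KT}. Part (b) is due to Khanin, Koci\'c and Mazzeo
\cite{KK,KKM}.

\begin{theo}\label{old3}
{\rm(a)} Two $C^4$ maps in $\cC$ with the same rotation number, each with a
single critical point of the same odd integer order, are $C^1$ conjugate.

{\rm(b)} There is a set $\mathcal R$ of full measure such that two maps with one
break point, $C^{2+\alpha}$ away from it, with the same jump ratio and the same
rotation number in $\mathcal R$, are $C^1$ conjugate.
\end{theo}

For several breaks see \cite{BT,GK,GGY}. In all these results on conjugacies,
the conjugacy is a homeomorphism by assumption. We ask instead what can be
recovered from $(S^1,l,f)$ regarded only as a nonsingular dynamical system. An
\textbf{isomorphism} from $f$ to $g$ is a measurable bijection $k$ between
invariant sets of full Lebesgue measure, such that $k$ and $k^{-1}$ preserve
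null sets and $k\circ f=g\circ k$. Our main result says that this structure
determines the circle itself.

\begin{theo}\label{main}
Let $f,g\in\cB\cup\cC$ have arbitrary irrational rotation numbers. Every
isomorphism $k$ from $f$ to $g$ agrees almost everywhere with a homeomorphism
of $S^1$, which is absolutely continuous together with its inverse. In
particular $\rho_g=\pm\rho_f$, the sign being the orientation of $k$. The maps
$f$ and $g$ belong to the same class, and in class $\cB$ we have
$\sigma_g=\sigma_f^{\pm1}$ with the same sign.
\end{theo}

If there is only one singular point, we can identify the homeomorphism.

\begin{theo}\label{one}
{\rm(a)} If $f\in\cB\cup\cC$ has exactly one break point or critical point,
then every isomorphism from $f$ to itself is an iterate $f^j$, $j\in\Z$.

{\rm(b)} If $f,g\in\cC$ are isomorphic and have one critical point each, then
the orders are equal, and every isomorphism maps the critical orbit of $f$ onto
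that of $g$.
\end{theo}

Together with Theorem \ref{old3} this gives a complete classification, in which
measurable conjugacy implies smooth conjugacy.

\begin{cor}\label{class}
{\rm(a)} Two $C^4$ maps in $\cC$, each with one critical point of odd integer
order, are isomorphic if and only if the orders agree and $\rho_g=\pm\rho_f$.

{\rm(b)} Let $f,g\in\cB$ have one break point each and be $C^{2+\alpha}$ away
from it, and let $\rho_f\in\mathcal R$. They are isomorphic if and only if
$(\rho_g,\sigma_g)$ equals $(\rho_f,\sigma_f)$ or $(-\rho_f,1/\sigma_f)$.

In both cases every isomorphism is $h\circ f^j$, where $h$ is a $C^1$
diffeomorphism and $j\in\Z$.
\end{cor}

For orbit equivalence the answer is the opposite one. The map $f$ is of
\textbf{type $\mathrm{III}_1$} if its Maharam extension
$(x,s)\mapsto(f(x),s-\log Df(x))$ is ergodic with respect to Lebesgue measure
on $S^1\times\R$. Such a map has no absolutely continuous $\sigma$-finite
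invariant measure, and any two such maps are orbit equivalent \cite{Kr}.

\begin{theo}\label{type}
Every $f\in\cB\cup\cC$ is of type $\mathrm{III}_1$.
\end{theo}

Theorem \ref{type} contains Theorems \ref{old1} and \ref{old2}, and it allows
infinitely many breaks.

\begin{rem}\rm
For rotation numbers of bounded type, the equality $\rho_g=\pm\rho_f$ has an
easy spectral proof. Indeed, the distance from $q_n\rho_g$ to $\Z$ must tend to
zero along the denominators $q_n$ of $\rho_f$, and this forces
$\rho_g\in\Z\rho_f+\Z$. For unbounded type, hence for almost every $\rho_f$,
uncountably many numbers pass this test. Our proof uses the nonlinearity
instead. We make no claim about maps with $\sigma_f=1$.
\end{rem}

The proof rests on the quantity $\log Df^{Q}(f^Ax)-\log Df^{Q}(x)$, where $A$
and $Q$ are close return times. An isomorphism preserves it up to a small
error. For suitable $Q$ it is nearly the displacement $f^Ax-x$ times a nonzero
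factor that does not depend on $A$. So an isomorphism preserves ratios of
displacements, and therefore the sequence of closest returns.

The use of shear to show that a measurable conjugacy is geometric goes back to
Ratner \cite{Ra}. Fr\c{a}czek and Lema\'nczyk \cite{FL} used it for special
flows whose roof function has a nonzero sum of jumps. For expanding circle
maps, Shub and Sullivan \cite{SS} proved that absolutely continuous conjugacies
are smooth. Theorem \ref{type} uses the method of essential values \cite{Sc},
and the approximation by coboundaries in Lemma \ref{tower} is as in \cite{Na}.

\section{Preliminaries and Notations}

Let $f\in\cB\cup\cC$, and write $\rho=\rho_f$, $\mu=\mu_f$. The map $h_f$ is a
homeomorphism, by Denjoy's theorem in class $\cB$ \cite{He} and by Yoccoz's
theorem in class $\cC$ \cite{Yo}. We write $|Y|$ for the length of an arc $Y$.
At a break point, $Df$ means the right derivative. Constants $C,c>0$ depend
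only on the maps, unless a subscript says otherwise. The level $n$ is always
assumed large.

Let $p_n/q_n$ be the convergents of $\rho$. For $A\in\Z$ let $p$ be the integer
nearest to $A\rho$, and put
$$\delta(A)=A\rho-p,\qquad d_A(x)=f^A(x)-x-p,\qquad \delta_n=|\delta(q_n)|.$$
The \textbf{displacement} $d_A$ has the sign of $\delta(A)$, and the arc from
$x$ to $x+d_A(x)$ has $\mu$-measure $|\delta(A)|$. So $|d_A|\le|d_B|$ whenever
$\delta(A)$ lies between $0$ and $\delta(B)$. Recall that
$\delta_{n-1}\ge\delta_n+\delta_{n+1}$ and that
\begin{equation}\label{best}
|\delta(A)|>\delta_n\qquad\text{if }0<|A|<q_{n+1},\ |A|\ne q_n .
\end{equation}

The \textbf{box} $B_n(x)$ is the arc which extends from $x$ by $\mu$-measure
$4\delta_{n-1}$ on each side. Put $r_n(x)=|B_n(x)|$. Then
$f(B_n(x))=B_n(f(x))$. The points $i\rho$, $0\le i<q_n$, cut the circle into
gaps of lengths between $\delta_{n-1}$ and $2\delta_{n-1}$. Hence the boxes
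$B_n(f^ix)$, $0\le i<q_n$, cover the circle with multiplicity at most $9$, and
\begin{equation}\label{mass}
1\le\sum_{i=0}^{q_n-1}r_n(f^ix)\le9 .
\end{equation}

For $f\in\cB$ we use the Denjoy inequality $|\log Df^{q_n}|\le v$, where
$v=\mathrm{Var}\log Df$ \cite{He}. For $f\in\cC$ we use two classical results of
Herman and \'Swi\c{a}tek; see \cite{Sw} and \cite{dFG2}.

\begin{itemize}
\item \textbf{Real bounds.} Let $b$ be a critical point and let $\Delta^{(n)}$
be the arc between $b$ and $f^{q_n}b$. Adjacent atoms of the partition
$\{f^i\Delta^{(n-1)}\}_{0\le i<q_n}\cup\{f^i\Delta^{(n)}\}_{0\le i<q_{n-1}}$
have comparable lengths, uniformly in $n$.
\item \textbf{Cross-ratio inequality.} For consecutive arcs $L,M,R$ put
$$Cr(L,M,R)=\frac{|L||R|}{|L\cup M||M\cup R|}.$$
If the arcs $f^i(L\cup M\cup R)$, $0\le i<j$, have intersection multiplicity at
most $m$, then $Cr(f^jL,f^jM,f^jR)\le C^m\,Cr(L,M,R)$.
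\end{itemize}

\begin{lemm}\label{real}
Intersecting arcs whose $\mu$-measures lie in $[2\delta_{n-1},30\delta_{n-1}]$
have comparable lengths. There is $\lambda<1$ with $r_{n+4}\le\lambda r_n$. If
$b$ is a critical point and $s\ge-1$ is fixed, then both arcs of $\mu$-measure
$\delta_{n+s}$ with endpoint $b$ have length comparable to $r_n(b)$.
\end{lemm}

\begin{proof}
In class $\cB$, adjacent arcs of measure $\delta_{n-1}$ are comparable, because
$f^{\pm q_{n-1}}$ maps one onto the other. In class $\cC$, each arc in the
statement contains an atom of the partition and meets boundedly many atoms.
This proves the first assertion. The box $B_n(x)$ contains $B_{n+4}(x)$
together with an adjacent arc of measure $2\delta_{n+3}$, which gives the
second. The arcs in the third assertion contain $\Delta^{(n+s)}$ or
$\Delta^{(n+s+1)}$, so the real bounds apply.
\end{proof}

For positive functions $u_n,v_n$ on $S^1$ we write $u_n\preceq v_n$ if
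$$\lim_{M\to\infty}\limsup_{n\to\infty}\ l\{u_n>Mv_n\}=0 ,$$
and $u_n\asymp v_n$ if both $u_n\preceq v_n$ and $v_n\preceq u_n$. These
relations survive composition with an isomorphism, and multiplication of one
side by a fixed positive measurable function.

By Lemma \ref{real}, $r_n$ varies by a bounded factor on a box. The middle
halves of boxes, in the sense of $\mu$, cover the circle with bounded
multiplicity. So to show that a set has small measure, it suffices to show that
it has small relative measure in the middle half of every box.

Finally, put
$$S_j(x)=\sum_{i=0}^{j-1}Df^i(x).$$
We shall see that $f$ is ergodic with respect to $l$. Being invertible and
nonatomic, it is then conservative. The Hurewicz ergodic theorem
\cite[Theorem 2.2.1]{Aa} states that for $\varphi\in L^1(l)$,
\begin{equation}\label{hur}
\frac1{S_j(x)}\sum_{i=0}^{j-1}\varphi(f^ix)Df^i(x)\longrightarrow
\int\varphi\,dl\qquad\text{for almost every }x .
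\end{equation}

\section{Distortion tools}

\begin{lemm}\label{upper}
Let $B=B_n(x)$ and $0\le j\le q_n$. Then
\begin{equation}\label{lip}
Df^j\le C\,|f^jB|/|B|\quad\text{on }B .
\end{equation}
In class $\cB$ the reverse inequality also holds, with a constant $c$. In class
$\cC$, every arc $Y\subset B$ with $|Y|\ge\eps|B|$ satisfies
$|f^jY|\ge c_\eps|f^jB|$. In both classes $f$ is ergodic with respect to $l$.
\end{lemm}

\begin{proof}
In class $\cB$ the oscillation of $\log Df^j$ on $B$ is at most $9v$.

In class $\cC$, let $Y=L\cup M\subset B$, where $L$ and $M$ are adjacent. Let
$R$ be the arc adjacent to $M$ which extends by measure $2\delta_{n-1}$ beyond
$B$. Then $|f^jR|\ge c|f^j(M\cup R)|$ by Lemma \ref{real}. The cross-ratio
inequality therefore gives
$$|f^jL|/|f^jY|\le C|L|/|Y| .$$
Take for $Y$ the longer of the two parts into which a point divides $B$, and
shrink $L$ to this point. This gives \eqref{lip}. The same inequality shows
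that removing a fraction at most $1/(2C)$ from one end of an arc leaves at least
half of the length of its image. An arc of relative length at least $\eps$ is
obtained from $B$ by $O(1+\log(1/\eps))$ such removals.

Let $x$ be a density point of an invariant set $E$. By \eqref{lip}, the
complement of $E$ has relative measure $o(1)$ in every $B_n(f^ix)$ with
$i<q_n$. By \eqref{mass} it is a null set.
\end{proof}

For $f\in\cB$ let $\eta=D\log Df$. This is a signed measure of total mass zero,
equal to $N\,dl$ plus an atomic measure, where $N\in L^1$. Thus
$$\Theta_f:=\int N\,dl=\log\sigma_f\ne0 .$$

\begin{lemm}\label{tower}
Let $f\in\cB$. Uniformly in $j\le q_n$ and in arcs $Y$ contained in a box of
level $n$,
$$\sum_{i=0}^{j-1}\int_{f^iY}N\,dl=\Theta_f\int_YS_j\,dl+o(1)
\qquad(n\to\infty).$$
\end{lemm}

\begin{proof}
A bounded function which annihilates all the functions $(u\circ f)Df-u$,
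$u\in L^\infty$, is invariant, and hence constant. By the Hahn--Banach theorem,
for any $\eps>0$ we can write $N=\Theta_f+(u\circ f)Df-u+N_1$ with $u$ bounded
and $\|N_1\|_1<\eps$. The terms with $u$ telescope to
$\int_{f^jY}u-\int_Yu=o(1)$. The term $N_1$ contributes at most $9\eps$.
\end{proof}

\begin{lemm}\label{convex}
Let $f\in\cC$, $j\le q_n$, $B=B_n(x_0)$ and $r=|B|$. Suppose that
$[x-4\eps r,x+4\eps r]$ lies in $B$ and contains no critical point of $f^j$. Put
$$u=\big(rDf^j/|f^jB|\big)^{-1/2},\qquad T=[x-\eps r,x+\eps r].$$
Then for $n\ge n(\eps)$ we have on $T$
$$c\le u\le C_\eps,\qquad |Du|\le C_\eps/r,\qquad \int_T|D^2u|\le C_\eps/r .$$
If $j=q_n$, then also $D^2u\ge c_\eps/r^2$ on $T$.
\end{lemm}

\begin{proof}
The Schwarzian derivative $\mathcal Sf$ is bounded above. Near a critical point
$b$ it satisfies $\mathcal Sf(y)\le-c|y-b|^{-2}$. By \eqref{lip} and
\eqref{mass},
\begin{equation}\label{schw}
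\mathcal Sf^j=\sum_{i<j}(\mathcal Sf\circ f^i)(Df^i)^2
\le Cr^{-2}\sum_{i<j}|f^iB|^2=o(r^{-2}).
\end{equation}
Since $D^2u=-\frac12u\,\mathcal Sf^j$, we get $D^2u\ge-o(r^{-2})u$.

By \eqref{lip}, $u\ge c$. By Lemma \ref{upper} and the mean value theorem,
$u\le C_\eps$ at some point on each side of $x$ whose distance from $x$ lies
between $2\eps r$ and $4\eps r$. Let $M$ be the maximum of $u$ between these
two points. Adding a quadratic function of size $o(M)$ makes $u$ convex there,
so $M\le2C_\eps$. The bounds on $Du$ and $D^2u$ are now the usual interior
bounds for a bounded convex function.

Let $j=q_n$ and $y\in T$. Fix a critical point $b$, and choose $i<q_n$ with
$f^iy\in B_n(b)$. The bound just proved, applied to $f^i$, gives
$Df^i(y)\ge c_\eps r_n(b)/r$. So the $i$-th term of the sum in \eqref{schw} is
at most $-c_\eps r^{-2}$ at $y$. The other terms add up to at most $o(r^{-2})$.
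\end{proof}

The next theorem collects the properties common to the two classes. We put
$$N_j=\Theta_fS_j\ \text{ in class }\cB,\qquad
N_j=D\log Df^j\ \text{ in class }\cC .$$

\begin{theo}\label{tools}
Let $f\in\cB\cup\cC$.
\begin{itemize}
\item[{\rm(a)}] $Df^{q_n}\le C$, $\ Df^{q_n}\asymp1$, and $r_nS_{q_n}\asymp1$.
\item[{\rm(b)}] For every $\eps>0$ there are $t>0$ and a sequence $o_n\to0$ with
the following property. For large $n$, every $j\le q_n$, and every $x$ outside
a set of measure $\eps$ which may depend on $n$ and $j$,
$$|\log Df^j(y)-\log Df^j(x)-N_j(x)(y-x)|\le\eps\frac{|y-x|}{r_n(x)}+o_n$$
whenever $|y-x|\le t\,r_n(x)$.
\item[{\rm(c)}] $r_n|N_{q_n}|\asymp1$.
\item[{\rm(d)}] $|d_{q_n}|\asymp|d_{-q_n}|\asymp r_n\asymp r_{n+1}$.
\end{itemize}
\end{theo}

\begin{proof}
We work in the middle half of a box $B$ of length $r$.

\emph{Parts {\rm(a)--(c)} in class $\cB$.} Lemma \ref{upper} and \eqref{mass}
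show that $r_nS_{q_n}$ is bounded above and below. With the Denjoy inequality
this gives (a) and (c).

Split the atomic part of $|\eta|$ into finitely many large atoms and a
remainder $\eta_1$ of mass less than $\eps_1$. The measures
$$\zeta(Y)=\sum_{i<q_n}|\eta|(f^iY),\qquad
\zeta_1(Y)=\sum_{i<q_n}\eta_1(f^iY)$$
on $B$ have masses at most $9v$ and $9\eps_1$. By the Hardy--Littlewood maximal
inequality, for $x$ outside a set of relative measure $\eps$ and all $y\in B$,
$$\zeta([x,y])\le\frac C\eps\,\frac{|y-x|}r,\qquad
\zeta_1([x,y])\le\frac{C\eps_1}\eps\,\frac{|y-x|}r .$$
Let $|y-x|\le tr$ with $t$ small. The first inequality shows that the arcs
$f^i[x,y]$, $i<q_n$, contain no large atom. It also shows that
$S_j/S_j(x)=1+O(t/\eps)$ on $[x,y]$. By Lemma \ref{tower}, the left side of the
inequality in (b) is at most
$$\frac{C(t+\eps_1)}\eps\,\frac{|y-x|}r+o(1).$$
Choosing first $\eps_1$ and then $t$ small proves (b).

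\emph{Parts {\rm(a)--(c)} in class $\cC$.} The box contains boundedly many
critical points of $f^{q_n}$, and they include those of $f^j$ for $j\le q_n$.
Remove their $8\eps r$-neighbourhoods, which have relative measure $O(\eps)$.
What is left is covered by the middle halves of $O(1/\eps)$ intervals $T$ as in
Lemma \ref{convex}. On these intervals $Df^j(x)$ is comparable to
$r_n(f^jx)/r_n(x)$ for all $j\le q_n$, with constants depending on $\eps$.
Together with \eqref{mass}, \eqref{lip} and Lemma \ref{real}, this gives (a).

The function $N_j=-2Du/u$ and its variation on $T$ are bounded by $C_\eps/r$.
By the maximal inequality, for $x$ outside a further set of relative measure
$\eps$, we have $|N_j(y)-N_j(x)|\le C_\eps|y-x|/r^2$ whenever
$|y-x|\le\eps r/2$. Integration gives (b). For $j=q_n$, the bound
$D^2u\ge c_\eps/r^2$ shows that the set where $|Du|\le\tau/r$ has relative
measure $O_\eps(\tau)$. This gives (c).

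\emph{Part {\rm(d)}.} We have $|d_{q_n}|\le r_{n+1}\le r_n$ and
$d_{-q_n}=-d_{q_n}\circ f^{-q_n}$. In view of (a), it suffices to prove
$r_n\preceq|d_{q_n}|$.

Fix $\eps$. By (c) there is $\kappa\in(0,1)$ such that $r_n|N_{q_n}|\ge\kappa$
outside a set of measure $\eps$. Apply (b) with $\kappa\eps/20$ in place of
$\eps$, and let $t$ be the resulting constant. Put
$E=\{|d_{q_n}|\le\tau r_n\}$, and suppose that $l(E)>5\eps$.

By a covering argument, the points $x\in E$ for which $E$ has relative measure
less than $\eps$ in the interval of radius $tr_n(x)$ about $x$ form a set of
measure at most $2\eps$. So there is a point $x$ outside all three exceptional
sets. Its interval contains points $y_1<y_2<y_3<y_4$ of $E$ with gaps at least
$\eps tr_n(x)/2$. By (b), the values of $\log Df^{q_n}$ on $[y_1,y_2]$ differ
from those on $[y_3,y_4]$ by at least $\kappa\eps t/3$. But the mean of
$Df^{q_n}$ on each of these two intervals is $1+O(\tau/(\eps t))$. This is a
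contradiction if $\tau$ is small.
\end{proof}

\section{The proofs of Theorems \ref{main}, \ref{one} and \ref{type}}

We first state the Lemmas we need. They are proved in Section 5. Objects which
belong to $g$ carry a prime, and $k$ is an isomorphism from $f$ to $g$.

\begin{defi}\rm
A sequence of integers $(A_i)$ is a \textbf{return sequence} for $f$ if
$\varphi\circ f^{A_i}\to\varphi$ and $\varphi\circ f^{-A_i}\to\varphi$ in
Lebesgue measure, for every measurable function $\varphi$ with values in a
separable metric space.
\end{defi}

\begin{lemm}\label{return}
The maps $f$ and $g$ have the same return sequences, and these form a group
under addition. If $n_i\to\infty$, then $(q_{n_i})$ is a return sequence. For
any return sequence, $\delta(A_i)\to0$ and the measures $E\mapsto l(f^{\pm A_i}E)$
are uniformly absolutely continuous.
\end{lemm}

From now on we omit the index $i$. The key step is that $k$ preserves ratios of
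displacements.

\begin{lemm}\label{key}
Let $A$ and $B$ be return sequences of nonzero integers. Put $w=|d_A|+|d_B|$ and
$w'=|d'_A|+|d'_B|$. Then
\begin{equation}\label{cross}
\frac{d_A\cdot(d'_B\circ k)-d_B\cdot(d'_A\circ k)}{w\cdot(w'\circ k)}
\longrightarrow0\quad\text{in measure.}
\end{equation}
If $f,g\in\cB$ and $k$ is a homeomorphism, then $\Theta_g=\pm\Theta_f$, the sign
being the orientation of $k$.
\end{lemm}

In the last two Lemmas, $k$ is an orientation preserving homeomorphism. Thus
$f$ and $g$ have the same $q_n$ and $\delta_n$. For singular points $b$ of $f$
and $b'$ of $g$ we consider the following property.
\begin{itemize}
\item[$(*)$] For every large $n$ there is an integer $j_n$ with $|j_n|<q_n$ such
that $k(b)$ and $g^{j_n}(b')$ bound an arc of $\mu_g$-measure less than
$\delta_{n+3}$.
\end{itemize}

\begin{lemm}\label{crit}
If $f\in\cC$, then $g\in\cC$. If $b$ and $b'$ are the only critical points of
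$f$ and $g$, then their orders are equal and $(*)$ holds.
\end{lemm}

\begin{lemm}\label{break}
If $f=g\in\cB$ has a single break point $b=b'$, then $(*)$ holds.
\end{lemm}

\noindent\textbf{Proof of Theorem \ref{main}.}
We claim that every large denominator $q'_m$ of $\rho_g$ is a denominator of
$\rho_f$. If not, there are infinitely many pairs $(n,m)$ with
$q_n<q'_m<q_{n+1}$. By \eqref{best}, applied to both rotation numbers,
$$|\delta(q_n)|<|\delta(q'_m)|,\qquad |\delta'(q'_m)|<|\delta'(q_n)| .$$
Choose the signs in $A=\pm q_n$ and $B=\pm q'_m$ so that
$0<\delta(A)<\delta(B)$. Both are return sequences by Lemma \ref{return}, and
$0<d_A<d_B$.

Since $0<|B-A|<q_{n+2}$, we have $\delta(B-A)\ge\delta_{n+1}$. Theorem
\ref{tools}(d) and uniform absolute continuity give
$$d_B-d_A=d_{B-A}\circ f^A\succeq r_n\ge d_A .$$
Hence $d_B-d_A\succeq w$. On the side of $g$, we have $|d'_A|\ge|d'_{\pm q'_m}|$
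for a suitable sign. So Theorem \ref{tools}(d) gives $|d'_A|\succeq w'$.

Suppose that $\delta'(A)$ and $\delta'(B)$ have the same sign. Then
$|d'_B|<|d'_A|$, so the modulus of the numerator in \eqref{cross} is at least
$(d_B-d_A)|d'_A\circ k|$. If they have opposite signs, it is at least
$d_B|d'_A\circ k|$. In both cases it is $\succeq w\cdot(w'\circ k)$. This
contradicts Lemma \ref{key} and proves the claim.

By symmetry the two sequences of denominators eventually coincide, say
$q_n=q'_{n+s}$. Since $p_nq_{n+1}\equiv\pm1\pmod{q_n}$, we get
$p'_{n+s}\equiv\pm p_n\pmod{q_n}$. Letting $n\to\infty$ gives
$\rho_g=\pm\rho_f$ modulo $1$.

The function $h_g\circ k\mp h_f$ is therefore $f$-invariant. By ergodicity it
equals a constant $\beta$ almost everywhere. So $k$ agrees almost everywhere
with the homeomorphism $h_g^{-1}\circ(\beta\pm h_f)$. This homeomorphism and its
inverse preserve null sets, so both are absolutely continuous.

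The reflection $g\mapsto-g(-x)$ preserves each of the two classes. So the
remaining assertions follow from Lemmas \ref{key} and \ref{crit}. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{one}.}
By Theorem \ref{main}, $k$ is a homeomorphism. If $f=g$, it preserves
orientation, because $\rho_f\ne-\rho_f$. In (b) we can arrange this by
reflecting $g$. By Lemmas \ref{crit} and \ref{break}, property $(*)$ holds, and
in (b) the orders agree. Now
$$|j_{n+1}-j_n|<q_{n+2},\qquad
|\delta(j_{n+1}-j_n)|<2\delta_{n+3}<\delta_{n+1}.$$
By \eqref{best}, $j_n$ is eventually equal to a constant $j$. Hence
$k(b)=g^j(b')$. If $f=g$, then $k$ and $f^j$ agree on the dense orbit of $b$, so
$k=f^j$. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{class}.}
The conditions are necessary by Theorems \ref{main} and \ref{one}(b). If they
hold, Theorem \ref{old3}, applied to $g$ or to its reflection, provides a $C^1$
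conjugacy $h$. For any isomorphism $k$, the map $h^{-1}\circ k$ commutes with
$f$. It is an iterate by Theorem \ref{one}(a). \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{type}.}
Let $\Psi(x,s)$ be a bounded invariant function of the Maharam extension.
Regard $\Psi_x=\Psi(x,\cdot)$ as an element of $L^1(\R,e^{-|s|}ds)$. Then
$$\Psi_{f^jx}(s)=\Psi_x(s+\log Df^j(x)).$$
The closed group of periods of $\Psi_x$ is invariant under $f$. So it equals a
fixed group $G$ for almost every $x$. If $G=\R$, then $\Psi$ is constant by the
ergodicity of $f$.

Suppose instead that $G\subset a\Z$ with $a>0$. By Lemma \ref{return},
$\Psi_{f^{q_n}x}\to\Psi_x$ in measure. By Theorem \ref{tools}(a),
$\log Df^{q_n}$ is bounded in measure. Translation acts continuously on
$\Psi_x$, so it follows that
\begin{equation}\label{latt}
\mathrm{dist}(\log Df^{q_n},a\Z)\to0\quad\text{in measure.}
\end{equation}

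By Theorem \ref{tools}(b) and (c), there are $\kappa,t>0$ and sets $X_n$ of
measure at least $1/2$ such that
$$\kappa\le|\log Df^{q_n}(y)-\log Df^{q_n}(x)|\le a/4$$
whenever $x\in X_n$ and $tr_n(x)/2\le|y-x|\le tr_n(x)$. Let $E_n$ be the set
where the distance in \eqref{latt} is at least $\kappa/2$. For
$x\in X_n\setminus E_n$, the set $E_n$ fills at least half of the interval of
radius $tr_n(x)$ about $x$. A covering argument gives
$l(X_n\setminus E_n)\le4\,l(E_n)$. This contradicts \eqref{latt}. \qed

\section{The proofs of Lemmas \ref{return}--\ref{break}}

\textbf{Proof of Lemma \ref{return}.}
Convergence in measure depends only on the measure class. This gives the first
assertion. Taking $\varphi=h_f$ shows that $\delta(A_i)\to0$. Taking indicator
functions shows that $l(f^{\pm A_i}E)\to l(E)$ for every measurable $E$. Uniform
absolute continuity follows from the Vitali--Hahn--Saks theorem. The identity
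$$\varphi\circ f^{A+B}-\varphi=(\varphi\circ f^A-\varphi)\circ f^B
+(\varphi\circ f^B-\varphi),$$
with distances in place of differences, now shows that sums of return sequences
are return sequences.

The maps $f^{\pm q_n}$ tend uniformly to the identity. They are uniformly
absolutely continuous by Theorem \ref{tools}(a). So $(q_{n_i})$ is a return
sequence by Lusin's theorem. \qed

\medskip
\noindent\textbf{Proof of Lemma \ref{key}.}
Let $J$ be the Jacobian of $k$, so that $l(kE)=\int_EJ\,dl$. The chain rule
gives
\begin{equation}\label{chain}
Dg^j(kx)=Df^j(x)\,J(f^jx)/J(x).
\end{equation}
Applying \eqref{hur} to $J$ we obtain
\begin{equation}\label{sums}
J(x)\,S'_j(kx)/S_j(x)\to1\quad\text{almost everywhere.}
\end{equation}
Let $m(n)$ be the least $m$ with $q'_m\ge q_n$. Then $S'_{q_n}$ lies between
$S'_{q'_{m(n)-1}}$ and $S'_{q'_{m(n)}}$. So \eqref{sums} and Theorem
\ref{tools}(a) and (d) give
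\begin{equation}\label{scale}
r'_{m(n)}\circ k\asymp r_n .
\end{equation}

Define $n=n_i$ and $m=m_i$ by
$$\delta_n\le\max(|\delta(A)|,|\delta(B)|)<\delta_{n-1},\qquad
\delta'_m\le\max(|\delta'(A)|,|\delta'(B)|)<\delta'_{m-1}.$$
Both tend to infinity. We have $w\le2r_n$ and $w'\le2r'_m$, and $w\asymp r_n$ by
Theorem \ref{tools}(d). Assertion \eqref{cross} is symmetric in $f$ and $g$, and
it may be checked along subsequences. So we may assume that $q_n\le q'_m$. Then
$m\ge m(n)$, and \eqref{scale} gives $w'\circ k\preceq w$.

For a fixed integer $K$ put
$$Q=q_{n-K},\qquad r=r_{n-K},\qquad r'=r'_{m(n-K)}\circ k .$$
Let $\theta>0$. There is $M\ge1$ such that for each $K$ and all large $i$,
outside a set of measure $\theta$,
\begin{equation}\label{M}
w'\circ k\le Mw,\qquad r'\ge r/M,\qquad r|N_Q|\ge1/M .
\end{equation}
The constant $M$ does not depend on $K$, because \eqref{scale} and Theorem
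\ref{tools}(c) hold along the whole sequence of levels.

Let $\eps>0$, and let $t$ be as in Theorem \ref{tools}(b) for both maps. By
Lemma \ref{real} we can fix $K$ so large that $2M^2r_n\le tr$. Then $w\le tr$,
and $w'\circ k\le tr'$ wherever \eqref{M} holds. Apply Theorem \ref{tools}(b)
with $j=Q$, to $f$ at level $n-K$ and to $g$ at level $m(n-K)$. Outside sets
whose measure tends to zero with $\theta$ and $\eps$, we get
\begin{align*}
\big|\log Df^Q(f^Ax)-\log Df^Q(x)-N_Q(x)d_A(x)\big|&\le\eps w/r+o(1),\\
\big|\log Dg^Q(g^Akx)-\log Dg^Q(kx)-N'_Q(kx)d'_A(kx)\big|&\le\eps M^2w/r+o(1).
\end{align*}
By \eqref{chain}, the two increments of logarithms differ by
$$\log J(f^{Q+A}x)-\log J(f^Ax)-\log J(f^Qx)+\log J(x).$$
This tends to zero in measure, since $A$, $Q$ and $Q+A$ are return sequences.
As $K$ is fixed, Theorem \ref{tools}(d) gives $w/r\succeq1$. So the terms which
tend to zero can be absorbed, and outside a set of small measure
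\begin{equation}\label{rel}
\big|N_Qd_A-(N'_Qd'_A)\circ k\big|\le3\eps M^2w/r .
\end{equation}

The same inequality holds for $B$. Multiply \eqref{rel} by $d'_B\circ k$,
multiply its analogue for $B$ by $d'_A\circ k$, and subtract. The terms with
$N'_Q$ cancel. By \eqref{M}, the modulus of the quotient in \eqref{cross} is at
most $3\eps M^3$. Letting first $\eps$ and then $\theta$ tend to zero proves
\eqref{cross}.

Now let $f,g\in\cB$, and let $k$ be a homeomorphism. Take $A=B=q_n$. The
denominators of the two rotation numbers agree, so \eqref{rel} applies. Almost
everywhere we have $(d'_A\circ k)/d_A\to Dk=\pm J$. By \eqref{sums},
$$(N'_Qd'_A)\circ k=\pm\Theta_gS_Qd_A(1+o(1)),\qquad
N_Qd_A=\Theta_fS_Qd_A .$$
Then \eqref{rel} and \eqref{M} give $|1\mp\Theta_g/\Theta_f|\le6\eps M^3$. Since
$\eps$ is arbitrary, $\Theta_g=\pm\Theta_f$. \qed

\medskip
The remaining two proofs start in the same way. Fix a point $x$ with
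$0<Dk(x)<\infty$, and put $r=r_n(x)$ and $r'=Dk(x)r$. At distance $O(r)$ from
$x$, the map $k$ is affine up to an error $o(r)$. For a singular point $b$ of
$f$, choose $0\le i<q_n$ such that $z=f^{-i}b$ lies within $\mu$-distance
$\delta_{n-1}$ of $x$. With suitable lifts, put
$$F_n(u)=\frac{f^{q_n}(z+ru)-z}{r},\qquad
G_n(u)=\frac{g^{q_n}(kz+r'u)-kz}{r'} .$$
Since $k$ is a conjugacy,
\begin{equation}\label{blow}
F_n-G_n\to0\quad\text{uniformly on bounded sets.}
\end{equation}

\noindent\textbf{Proof of Lemma \ref{crit}.}
Let $b$ have order $\gamma$. Write $f^{q_n}=f^{q_n-i-1}\circ f\circ f^i$, and
apply \eqref{lip} to the two outer factors. For small $u$ this gives
\begin{equation}\label{power}
|F_n(u)-F_n(0)|\le C|u|^\gamma .
\end{equation}
If $g\in\cB$, then $DG_n\ge c$ by the Denjoy inequality. This contradicts
\eqref{blow} and \eqref{power}, so $g\in\cC$. For the same reason, now using
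Lemma \ref{convex}, $g^{q_n}$ has a critical point $z'$ with $z'-kz=o(r)$.

Suppose that $b$ and $b'$ are the only critical points. Then $z'=g^{-i'}b'$ with
$0\le i'<q_n$. By \eqref{lip}, the distance from $g^{i'}(kz)=g^{i'-i}(kb)$ to
$b'$ is $o(r'_n(b'))$. By Lemma \ref{real}, the arc between these two points has
measure less than $\delta_{n+3}$. This is $(*)$ with $j_n=i-i'$.

It remains to compare the orders. Consider an arc of $\mu$-measure
$\delta_{n-1}$ with an endpoint $f^{-s}b$, $0\le s<q_n$. Its image under $f^s$
has length at least $c\,r_n(b)$, by Lemma \ref{real}. By \eqref{lip}, the arc
itself has length at least $c\,r_n(f^{-s}b)$. Hence $z$ is at a definite
relative distance from the critical points of $f^i$, and $f(b)$ is at a definite
relative distance from those of $f^{q_n-i-1}$. Lemma \ref{convex} then applies
to both outer factors, and gives the reverse of \eqref{power} with a constant
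$c$. The same holds for $g$ at $z'$. By \eqref{blow} the two orders are equal.
\qed

\medskip
\noindent\textbf{Proof of Lemma \ref{break}.}
It suffices to prove that every subsequence of levels has a further subsequence
along which $(*)$ holds.

The break points of $f^{q_n}$ are at $\mu$-distance at least $\delta_{n-1}$ from
each other. So on a fixed small interval $|u|\le u_0$, each of $F_n$ and $G_n$
has at most one break. On this interval the functions
$$W_n(u)=rS_{q_n}(z+ru),\qquad W'_n(u)=r'S_{q_n}(kz+r'u)$$
are bounded above and below. They are equicontinuous on each side of the break.
Indeed, on an arc $Y$ without breaks, $\log S_{q_n}$ oscillates by at most
$\sum_{s<q_n}\int_{f^sY}|N|$, and this is small when $|Y|/r$ is small.

By Lemma \ref{tower}, along a subsequence $F_n\to F$ and $W_n\to W$, where $F$
has a break at $0$ and $D\log DF=\Theta_fW$ elsewhere. The same reasoning applies
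to $G_n$, which has the same limit $F$ by \eqref{blow}. Hence $f^{q_n}$ has a
break point $z'=f^{-i'}b$, $0\le i'<q_n$, with $z'-kz=o(r)$. Moreover, the
one-sided values of $W_n$ and $W'_n$ at their breaks have the same limits.

Put
$$m_1=rS_{i+1}(z),\qquad m_2=r\sum_{s=i+1}^{q_n-1}Df^s_+(z),$$
and define $m'_1,m'_2$ in the same way from $r',z',i'$. The one-sided values of
$W_n$ at $0$ are $m_1+m_2$ and $m_1+\sigma_fm_2$. Since $\sigma_f\ne1$, it
follows that $m_1-m'_1\to0$ and $m_2-m'_2\to0$.

Let $j=i-i'$, so that $z'=f^jz$. Exchanging $z$ with $z'$ and $k$ with $k^{-1}$
if necessary, we may assume that $j\ge0$. Put
$$\Lambda=\frac r{r'}Df^j(z),\qquad e=rS_j(z),\qquad
e'=r\sum_{s=q_n}^{q_n+j-1}Df^s_+(z).$$
By Lemma \ref{upper}, $\Lambda$ is bounded above and below. By the Denjoy
inequality, $e'$ is comparable to $e$. The chain rule gives
$$m_1=e+\Lambda m'_1,\qquad \Lambda m'_2=m_2+e' .$$
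Pass to limits along a subsequence. Then $(1-\Lambda)m_1=e$ and
$(\Lambda-1)m_2=e'$. If $e>0$, these equations give both $\Lambda<1$ and
$\Lambda>1$. So $e=e'=0$, and $\Lambda=1$ because $m_1+m_2>0$.

The map $f^j$ has no break on $U=[z-u_0r,z+u_0r]$. Since $e\to0$, Lemma
\ref{tower} shows that $\log Df^j$ has oscillation $o(1)$ on $U$. Its slope
there tends to $Dk(x)$, and $f^jz-kz=o(r)$. Hence the map $\chi=f^{-j}\circ k$
moves the points of $U$ by $o(r)$.

The map $\chi$ commutes with $f$. So by Lemma \ref{upper},
$|\chi(y)-y|=o(r_n(y))$ on $\bigcup_{s<q_n}f^sU$. By \eqref{mass} this set has
measure at least $c$.

In the coordinate $h_f$, the map $\chi$ is a rotation by some angle $\beta$. If
$|\beta|\ge\delta_{n+3}$, then $|\chi(y)-y|\ge|d_{\pm q_{n+3}}(y)|$ for a
suitable sign. The right side is $\succeq r_n$ by Theorem \ref{tools}(d), which
contradicts the previous paragraph. Thus $|\beta|<\delta_{n+3}$, and this is
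$(*)$. \qed

\end{document}
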